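\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,enumerate,geometry}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\Ad}{{\rm Ad}\,}
\newcommand{\Nm}{{\rm N}}
\newcommand{\qed}{\enspace\vrule height6pt width4pt depth2pt}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{$\qed$\par\bigskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
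\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{From the Chebotarev Theorem to the congruence subgroup property of unit groups and other arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a method, independent of the type of the group, to show that the congruence kernel of an $S$-arithmetic group over a number field is finite. For every simply connected absolutely almost simple group that satisfies the Margulis--Platonov conjecture, it proves Serre's congruence subgroup conjecture when the $S$-rank exceeds a constant depending only on the Killing--Cartan type. Under the generalized Riemann hypothesis it proves the conjecture for every $S$-rank at least two. The main difficulty is to deal with anisotropic groups, which have no unipotent elements. For these we study the centralizer of a random element. The results apply to the division algebras that are exceptional components of rational group algebras of finite groups.
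\end{abstract}

\section{Introduction}

Most of what is known about subgroups of finite index in the unit group $\U(\Z G)$ of the integral group ring of a finite group $G$ depends on the congruence subgroup problem. Its solution for $\SL_n$, begun in \cite{BMS,Serre}, is the reason why Bass units and bicyclic units generate a subgroup of finite index for many groups $G$, as was shown by Ritter and Sehgal \cite{RS} and by Jespers and Leal \cite{JL}. The simple components of $\Q G$ to which it does not apply are called exceptional. Jespers, Juriaans, Kiefer, de A. e Silva and Souza Filho \cite{JJKSS} treat the components that act on the hyperbolic plane or on hyperbolic three space. They leave aside the division algebras of higher rank, such as the quaternion algebra that occurs for $Q_8\times C_7$. The same algebras are the obstacle met by Caicedo and del R\'{\i}o \cite{CdR} in their study of the congruence kernel of $\U(\Z G)$. The difficulty is common to all anisotropic groups, and we work in that generality.

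Let $\G$ be an absolutely almost simple simply connected algebraic group over a number field $K$. Let $S$ be a set of places of $K$. We always assume that $S$ contains the archimedean places and that $\G$ is isotropic at every finite place of $S$. The completion of $\G(K)$ with respect to the $S$-arithmetic subgroups maps onto its completion with respect to the $S$-congruence subgroups. The kernel $C^S(\G)$ is the \emph{congruence kernel}. Serre \cite{Serre} conjectured that it is finite whenever
$$\rk_S\G=\sum_{v\in S}\rk_{K_v}\G\geq 2 .$$

Results on this conjecture are stated under the Margulis--Platonov conjecture (MP). It says that every non-central normal subgroup of $\G(K)$ is the preimage of an open normal subgroup of $\prod\G(K_v)$, where $v$ runs through the finite places at which $\G$ is anisotropic. It is a published theorem for most groups, among them the norm one groups of all division algebras (see \cite{Segev,SegevSeitz} and \cite[3.5]{PRsurvey}). A proof for all groups over number fields is given in the recent preprint \cite{OAI}. We keep (MP) as a hypothesis, so that nothing below depends on that preprint.

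Raghunathan \cite{Rag} proved Serre's conjecture for $K$-isotropic groups. Kneser, Rapinchuk and Tomanov proved it for many anisotropic groups, by arguments that depend on the type and use large semisimple subgroups; we refer to \cite{PlR,PRsurvey}. These arguments do not cover the norm one groups of division algebras, nor all unitary groups over division algebras, triality forms of $D_4$ or forms of $E_6$. Arguments that work for all types have required $S$ to be infinite. Prasad and Rapinchuk treated cofinite sets \cite{PRmeta} and sets that contain a generalized arithmetic progression \cite{PRkernel}. The latest result, due to Rapinchuk \cite{Rap}, deals with sets of positive Dirichlet density.

In this paper we prove the following result, for finite sets $S$ and for all types.

\begin{theorem}\label{main}
For every Killing--Cartan type there is an integer $r_0\geq2$ with the following property. Let $\G$ be a group of this type over any number field $K$, satisfying (MP), and let $S$ be finite. Suppose that one of the following conditions holds.
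\begin{enumerate}[(i)]
\item $\rk_S\G\geq r_0$.
\item $\rk_S\G\geq2$, and the Dedekind zeta functions of number fields satisfy the Riemann hypothesis (GRH).
\end{enumerate}
Then $C^S(\G)$ is central. Hence it is a finite cyclic group whose order divides the number of roots of unity in $K$, and it is trivial if $S$ contains a finite place.
\end{theorem}

In both parts $S$ may consist of the archimedean places only. Part (ii) says that the whole higher rank conjecture over number fields follows from (MP) and GRH. We have not been able to remove GRH when $2\leq\rk_S\G<r_0$; Remark~\ref{obstacle} explains why.

The proof compares two estimates for the centralizer of a random element $\gamma$ of an arithmetic subgroup. This centralizer is the group of units of a torus, and in higher rank it contains a unit $\delta$ independent of $\gamma$. Take a large prime $p$ and consider the places $v$ at which a given eigenvalue of $\gamma$ is a $p$-th power. By the Chebotarev theorem, the corresponding eigenvalue of $\delta$ is a $p$-th power at only about one in $p$ of them. On the other hand, suppose that the congruence kernel is not central. Then one can multiply $\gamma$ by a short word so that \emph{every} element of the centralizer of the product has this property at $v$. The word depends on $v$. However, we show that multiplication by a short word hardly changes the distribution of the $\G(K)$-conjugacy class of $\gamma$. So the proportion of such places is bounded below independently of $p$, which is a contradiction.

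The use of units of tori to prove centrality goes back to Serre \cite{Serre}, and is the basis of \cite{PRkernel,Rap}. Comparing two units through Kummer theory is familiar from the support problem \cite{CS}. We count lattice points by means of the spectral gap, as in \cite{GN}, and obtain generic tori from local conditions, as in \cite{PRgeneric}. The shrinking of supports by commutators is a known device for products of simple groups, see \cite{BS}. In part (i), GRH is replaced by a large sieve argument in the tradition of Linnik, of the kind developed for families of $L$-functions in \cite{DK,LTZ}.

In Section 2 we recall the results that we need, and attach a finite simple group to a non-central congruence kernel. In Section 3 we prove the lower bound described above. In Section 4 we prove the upper bound, and deduce Theorem~\ref{main}. In Section 5 we return to group rings.

\section{Preliminaries}

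Our standard reference for arithmetic groups is \cite{PlR}. Let $S$ be finite with $\rk_S\G\geq2$. We write $d$, $r$, $\Phi$ and $W$ for the dimension, the absolute rank, the root system and the Weyl group of $\G$. Let $K_0/K$ be the smallest Galois extension over which $\G$ is an inner form. Absolute values are normalized so that the product formula holds. A finite place $v$ is identified with its prime ideal; it has valuation ring $\oo_v$, uniformizer $\varpi_v$ and residue field of order $q_v$.

Let $\A$ be the ring of adeles, let $\A_S$ be the ring of adeles outside $S$, and put $G_S=\prod_{v\in S}\G(K_v)$. By strong approximation there is an exact sequence
$$1\longrightarrow C\longrightarrow\widehat G\stackrel{\pi}{\longrightarrow}\G(\A_S)\longrightarrow1,$$
where $\widehat G$ is the $S$-arithmetic completion of $\G(K)$ and $C=C^S(\G)$ is profinite. Let $C_1$ be the closure of $[C,\widehat G]$ and put $Z=C/C_1$. So $C$ is central if and only if $C_1=1$.

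\begin{theorem}\label{known}
\begin{enumerate}[(i)]
\item \cite{Rag} If $\G$ is $K$-isotropic, then $C$ is central.
\item \cite{PRmeta}, \cite[3.6 and Theorems 2, 3]{PRsurvey} The group $Z$ is finite. If (MP) holds and $C$ is central, then $C$ embeds in the group of roots of unity of $K$, and $C=1$ if $S$ contains a finite place.
\item \cite[Theorem 1.1]{Rap} Suppose that (MP) holds. If $P$ is a set of places of positive Dirichlet density, all of which split completely in $K_0$ and are isotropic for $\G$, then $C^{S\cup P}(\G)=1$.
\end{enumerate}
\end{theorem}

So from now on $\G$ is $K$-anisotropic. Then $X=\G(K)\backslash\G(\A)$ is compact, and we give it volume $1$. We use Clozel's theorem on property $(\tau)$ in the following uniform form. A \emph{good} maximal compact subgroup of $\G(K_v)$ is a special one if $v$ is finite, and an arbitrary one otherwise.

\begin{theorem}\cite{Clozel}, \cite[Section 3]{GMO}, \cite[Section 4]{EMMV}\label{tau}
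There is a number $\eta>0$, depending only on $d$, with the following property. Let $v$ be a place at which $\G$ is isotropic. If $\xi,\xi'\in L^2(X)$ have mean zero and are fixed by a good maximal compact subgroup of $\G(K_v)$, then
$$|\langle g\xi,\xi'\rangle|\ll\|\Ad g\|_v^{-\eta}\,\|\xi\|_2\|\xi'\|_2\qquad(g\in\G(K_v)).$$
For the subgroups $\G(\oo_v)$ one implied constant serves for almost all $v$.
\end{theorem}

\emph{Throughout the rest of this section, Section 3 and the proof of Theorem~\ref{main}, we suppose that $C_1\neq1$.} Choose a continuous homomorphism $\varphi$ of $C_1$ onto a finite simple group $F$, possibly abelian. Put $e=|Z|$ and $\widetilde G=\widehat G/C_1$, a central extension of $\G(\A_S)$ by $Z$.

Take a compact open subgroup of $\widehat G$ containing $C$, and in it an open normal subgroup whose intersection with $C$ lies in $\ker\varphi$. Multiplying the latter by $C_1$ and shrinking, we get a compact open subgroup $\widehat U$ of $\widehat G$ such that
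$$\widehat U\cap C=C_1,\qquad\varphi\mbox{ extends to }\widehat U,\qquad U=\pi(\widehat U)=\prod_{v\notin S}U_v.$$
Thus $\widehat U/C_1=s(U)$ for a continuous section $s:U\rightarrow\widetilde G$. Put
$$\Gamma=\G(K)\cap U,\qquad\Gamma_1=\G(K)\cap\widehat U .$$
Then $\Gamma/\Gamma_1\cong Z$. The group $\Gamma$ is a cocompact lattice in $G_S$. So, for a fixed word length $|\cdot|$ on $\Gamma$, the number $1+|\gamma|$ is comparable to $1+\max_{v\in S}\log\|\Ad\gamma\|_v$.

Fix a finite set $\Sigma\supseteq S$ so large that for $v\notin\Sigma$ the group $\G$ is reductive over $\oo_v$, we have $U_v=\G(\oo_v)$, and the residue characteristic is large in terms of $\G$, $e$ and $F$. For an ideal $\m$ prime to $\Sigma$, let $U(\m)$ and $\Gamma(\m)$ be the kernels of the reduction maps from $U$ and $\Gamma$ onto $\G(\oo/\m)$. Implied constants may depend on all the objects fixed so far.

We call $v$ \emph{split} if $v\notin\Sigma$ and $v$ splits completely in $K_0$. Then $\G$ is split over $\oo_v$. For such a place let $\widetilde G_v$ be the commutator subgroup of the preimage of $\G(K_v)$ in $\widetilde G$. It is normal in $\widetilde G$ and maps onto $\G(K_v)$. Since $Z$ is central, it commutes with every element whose image has trivial $v$-component.

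Write $[\varphi]$ for the homomorphism $\varphi:C_1\rightarrow F$ if $F$ is abelian, and for its kernel otherwise. The group $\widetilde G$ acts on such objects by conjugation, and $s(U)$ fixes $[\varphi]$. We call a split place $v$ \emph{fixing} if $\widetilde G_v$ fixes $[\varphi]$, and \emph{moving} otherwise. The next lemma is in the spirit of the centrality criteria in \cite{PRkernel}.

\begin{lemma}\label{fixing}
If $P$ is a set of fixing places, then $C^{S\cup P}(\G)\neq1$.
\end{lemma}

\begin{proof}
Suppose that $C^{S\cup P}(\G)=1$. Let $G_P\subseteq\G(\A_S)$ be the restricted product of the groups $\G(K_v)$ with $v\in P$. We claim that every closed normal subgroup $J$ of $\widehat G$ with $\pi(J)=G_P$ contains $C$. Indeed, put $H=\pi^{-1}(G_PU)$. Then $H/J$ is profinite. An open subgroup of finite index in $H$ meets $\G(K)$ in an $(S\cup P)$-arithmetic group, which is a congruence subgroup by assumption. So it contains $C$, and the claim follows.

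Now let $J$ be the preimage in $\widehat G$ of the closed subgroup generated by the groups $\widetilde G_v$ with $v\in P$. As $\pi$ is a closed map, $\pi(J)=G_P$. Being normal, $J$ fixes all conjugates of $[\varphi]$. Let $C_2\neq C_1$ be the intersection of the kernels of all conjugates of $\varphi$.

Suppose that $F$ is not abelian. The centralizer of $C_1/C_2$ in $J$ is closed and normal in $\widehat G$, and it contains all $|{\rm Aut}\,F|$-th powers of elements of $J$. So it maps onto $G_P$. By the claim it contains $C_1$, which is absurd.

Suppose that $F$ is abelian. By the claim, the closure of $[J,J]$ contains $C$, and so equals $J$. The group $J$ acts trivially on $C/C_1$ and on $C_1/C_2$. Hence it acts on $C/C_2$ through an abelian group, and thus trivially. If $\pi(g)$ has trivial components at $P$, then $x\mapsto[g,x]$ is a continuous homomorphism from $J$ to the abelian group $C/C_2$, so it is trivial as well. These elements $g$ and $J$ together generate $\widehat G$. Therefore $[C,\widehat G]\subseteq C_2$, a contradiction.
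\end{proof}

We finish with some facts on the discriminant, see \cite{Steinberg} and \cite[Section 7]{Kottwitz}. This is the class function $D$ on $\G$ that equals $\prod_{\alpha\in\Phi}(1-\alpha)$ on a maximal torus. The hypersurface $D=0$ in $\G$ is reduced. We call $\gamma$ \emph{regular} if $D(\gamma)\neq0$; its centralizer $T_\gamma$ is then a maximal torus. Suppose that $v\notin\Sigma$, that $\gamma\in\G(\oo_v)$ and that $D(\gamma)$ is a unit. Then $T_\gamma$ is a torus over $\oo_v$, and
\begin{equation}\label{kott}
\{g\in\G(K_v)\mid g^{-1}\gamma g\in\G(\oo_v)\}=T_\gamma(K_v)\,\G(\oo_v).
\end{equation}

\section{Towards elements with a small centralizer}

In this section we define random elements of $\Gamma$ and show that a short word does not affect the distribution of their conjugacy classes. We then construct short words that restrict the centralizer. The hypothesis $\rk_S\G\geq2$ plays no role yet.

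Normalize Haar measure so that $U$ has volume $1$. For $v\in S$ choose a maximal $K_v$-split torus, with centralizer $M_v\subseteq\G(K_v)$, and opposite minimal parabolic subgroups $M_vN_v^{\pm}$. Let $M$ and $N^\pm$ be the products of these groups over $S$. Let $\KK$ be a product of good maximal compact subgroups with $G_S=N^-M\KK$. For a relative root $\beta$, the homomorphism $|\beta|_v$ extends uniquely to $M_v$.

Fix an isotropic place $v_0\in S$. For a large number $\tau$ put $\tau_{v_0}=\tau$, and $\tau_v=\tau/|S|$ for the other $v\in S$. Consider the compact set
$$\Omega_\tau=\{m\in M\mid\tau_v\leq\log|\beta(m_v)|_v\leq2\tau_v\mbox{ for all }v\in S\mbox{ and all simple relative roots }\beta\}.$$
Fix a non-negative $\KK$-bi-invariant function $\omega\in C_c(G_S)$ of integral $1$. Denote the Dirac measure at $g$ by $[g]$, and let $f_\tau$ be the average of $\omega*[m]*\omega$ over $m\in\Omega_\tau$. Let $\PP$ be the probability measure on $\Gamma$ proportional to $f_\tau$. The expressions $o(1)$ and ``with high probability'' refer to $\tau\rightarrow\infty$.

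\begin{lemma}\label{count}
Fix $\KK$-bi-invariant $\omega_1,\omega_2\in C_c(G_S)$. Let $g\in G_S$, let $h$ be a function on $U/U(\m)$, extended by zero to $\G(\A_S)$, and put $f=(\omega_1*[g]*\omega_2)\otimes h$. Then, uniformly in $y,y'\in\G(\A)$,
$$\sum_{\gamma\in\G(K)}f(y^{-1}\gamma y')=\int f+O\left(\|\Ad g\|_{v_0}^{-\eta}\,\Nm\m^{d}\,\|h\|_1\right).$$
For fixed $h$, $y$, $y'$ and arbitrary $\omega_1,\omega_2\in C_c(G_S)$, the sum tends to $\int f$ as $g_{v_0}\rightarrow\infty$.
\end{lemma}

\begin{proof}
Let $\epsilon$ be the characteristic function of $U(\m)$, scaled to have integral $1$. Define functions on $X$ by
$$\xi(z)=\sum_\gamma(\omega_1\otimes\epsilon)(y^{-1}\gamma z),\qquad\xi'(z)=\sum_\gamma(\omega_2\otimes\epsilon)(z^{-1}\gamma y').$$
They have means $\int\omega_1$ and $\int\omega_2$, bounded $L^1$-norms, and, as $X$ is compact, suprema $O(\Nm\m^d)$. So their $L^2$-norms are $O(\Nm\m^{d/2})$. The sum in the statement equals $\int_Uh(u)\int_X\xi(z)\xi'(zgu)\,dz\,du$. The first assertion now follows from Theorem~\ref{tau}. The second follows from the Howe--Moore theorem, since by strong approximation only the constant functions are fixed by $\G(K_{v_0})$.
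\end{proof}

In particular, for every subset $Y$ of $\G(\oo/\m)$,
\begin{equation}\label{level}
\PP(\gamma\bmod\m\in Y)=\frac{|Y|}{|\G(\oo/\m)|}\left(1+O(e^{-\eta\tau}\Nm\m^d)\right).
\end{equation}
Taking for $\tau$ a large multiple of $\log\Nm\m$, we see that every coset of $\Gamma(\m)$ in $\Gamma$ contains an element of length $O(\log\Nm\m)$. By Schreier's lemma, $\Gamma(\m)$ is generated by elements of length $O(\log\Nm\m)$.

The next proposition is what allows us to use a different word for each place.

\begin{proposition}\label{mixing}
Let $\cS$ be any subset of $\G(K)$ that is invariant under conjugation by $\G(K)$. Let $\log\Nm\n\leq\tau^{1/2}$, let $x\in\G(\oo/\n)$, and let $w\in\Gamma(\n)$ with $|w|\leq\tau^{1/2}$. Then
$$\PP(\gamma w\in\cS\mid\gamma\equiv x\bmod\n)=\PP(\gamma\in\cS\mid\gamma\equiv x\bmod\n)+o(1),$$
uniformly in $\cS$, $\n$, $x$ and $w$.
\end{proposition}

\begin{proof}
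Let $h_x$ be the characteristic function of the class $x$ in $U$, scaled to have integral $1$. Regard $w$ as an element of $G_S$, and put
$$f=(f_\tau*[w])\otimes h_x,\qquad k_w(y)=\sum_{\gamma\in\cS}f(y^{-1}\gamma y)\quad(y\in X).$$
By Lemma~\ref{count}, applied with $y'=yw^{-1}$, we have $0\leq k_w\leq1+o(1)$. The left side of the assertion is $k_w(1)+o(1)$, and the probability on the right is $k_1(1)+o(1)$. So it suffices to prove
\begin{equation}\label{two}
\int_Xk_w=\int_Xk_1+o(1)\qquad\mbox{and}\qquad k_w(1)=\int_Xk_w+o(1).
\end{equation}
Fix a non-negative $\KK$-bi-invariant $\omega^+\in C_c(G_S)$ that is at least $1$ on a neighbourhood of the support of $\omega$.

\emph{Step 1: the first equality.} The integral $\int k_w$ does not change when $f$ is conjugated by an element of $\KK$. Since convolution of $\KK$-bi-invariant measures is commutative, the average of the $\KK$-conjugates of $f_\tau*[w]$ is the average of $\omega*[m\kappa w]*\omega$ over $m\in\Omega_\tau$ and $\kappa\in\KK$.

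Write $\kappa w=nm'\kappa'$ with $n\in N^-$, $m'\in M$ and $\kappa'\in\KK$. The norms of $n$ and $m'$ are $\exp(O(\tau^{1/2}))$. So $mnm^{-1}$ tends to $1$ uniformly, and
$$|\omega*[m\kappa w]*\omega-\omega*[mm']*\omega|\leq o(1)\cdot\omega^+*[mm']*\omega .$$
Moreover, $\Omega_\tau m'$ and $\Omega_\tau$ differ in a set of relative measure $o(1)$. By Lemma~\ref{count}, both errors contribute $o(1)$ to the integral. This proves the first equality.

\emph{Step 2: a symmetry.} Let $\cQ$ be the set of split places $u$ with $L<q_u\leq2L$, where $L=\exp(\tau^{2/3})$. So $|\cQ|\gg L/\log L$. For $u\in\cQ$ put $D_u=U_u\,\beta^\vee(\varpi_u)\,U_u$, with $\beta^\vee$ a coroot. Then $D_u=D_u^{-1}$. Let $H_u$ be the operator of averaging over right translates by $D_u$. For bounded real functions $h_1,h_2$ on $X$ that are invariant under all $U_u$ with $u\in\cQ$, put
$$B_u(h_1,h_2)=\int_Xh_1(y)\sum_{\gamma\in\cS}f(y^{-1}\gamma y)\,Z_{u,y}(y^{-1}\gamma y)\,dy .$$
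Here $Z_{u,y}$ depends only on the $u$-component $z\in U_u$. It is zero if $D(z)$ is not a unit, and otherwise
$$Z_{u,y}(z)=\sum_{g\in D_u/U_u,\ g^{-1}zg\in U_u}h_2(yg).$$
The substitution $(y,g)\mapsto(yg,g^{-1})$ shows that $B_u(h_1,h_2)=B_u(h_2,h_1)$.

The function $Z_{u,y}$ depends only on $z$ modulo $u^3$. By (\ref{kott}), the cosets in the sum correspond to coroots of $T_z$, so $|Z_{u,y}|\leq|\Phi|\,\|h_2\|_\infty$. The mean of $Z_{u,y}$ over $U_u$ is $c_uH_uh_2(y)$, where $c_u$ is the proportion of elements of $U_u\cap gU_ug^{-1}$ that are regular modulo $u$. This group reduces onto a parabolic subgroup, so $c_u=1+O(1/q_u)$.

Now expand the square below and apply Lemma~\ref{count} with $\m=\n u^3u'^3$. This gives
$$\sum_{\gamma\in\G(K)}f(y^{-1}\gamma y)\Big(\frac1{|\cQ|}\sum_{u\in\cQ}\big(Z_{u,y}(y^{-1}\gamma y)-c_uH_uh_2(y)\big)\Big)^2\ll\frac{\|h_2\|_\infty^2}{|\cQ|}.$$
Let $H$ be the average of the operators $c_uH_u$. By the Cauchy--Schwarz inequality, the average of the numbers $B_u(h_1,h_2)$ is $\int k_wh_1Hh_2$, up to an error $O(\|h_1\|_\infty\|h_2\|_\infty|\cQ|^{-1/2})$. By symmetry we obtain
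\begin{equation}\label{sym}
\int_Xk_w\,h_1\,Hh_2=\int_Xk_w\,h_2\,Hh_1+O\left(\|h_1\|_\infty\|h_2\|_\infty|\cQ|^{-1/2}\right).
\end{equation}

\emph{Step 3: the second equality.} Let $\varepsilon>0$. Choose a symmetric neighbourhood $O_\varepsilon$ of $1$ in $G_S$ such that left or right translation by its elements changes $\omega$ by at most $\varepsilon\omega^+$. Put $O=(O_\varepsilon\cap w^{-1}O_\varepsilon w)\times U(\n)$. Since $g^{-1}\gamma gw^{-1}=g^{-1}(\gamma w^{-1})(wgw^{-1})$, Lemma~\ref{count} gives $k_w(y)=k_w(1)+O(\varepsilon)$ for $y\in O$.

Let $h$ be the density of the image in $X$ of the normalized Haar measure on $O$. Then $\|h\|_\infty\ll_\varepsilon\exp(O(\tau^{1/2}))$. We have $H1=1+o(1)$, and Theorem~\ref{tau} gives $\|Hh-H1\|_2\ll L^{-\eta}\|h\|_2=o(1)$. So (\ref{sym}), with $h_1=h$ and $h_2=1$, yields $k_w(1)=\int k_w+O(\varepsilon)+o(1)$. This completes the proof of (\ref{two}).
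\end{proof}

We now turn to the construction of the short words. If $F$ is not abelian we need the following lemma.

\begin{lemma}\label{isolate}
Let $F$ be a non-abelian finite simple group. Let $\Lambda\leq\Gamma$ be generated by elements of length at most $\lambda$, and let $Y$ be a finite non-empty set of normal subgroups of $\Lambda$ with quotient $F$. Then there is $y_1\in Y$ such that every element of $\Lambda/y_1$ is represented by an element of length $O(\lambda\log^2(2|Y|))$ that lies in all the other members of $Y$. The implied constant depends only on $F$.
\end{lemma}

\begin{proof}
Choose epimorphisms $\psi_y:\Lambda\rightarrow F$ with kernel $y$, and put ${\rm supp}(w)=\{y\mid\psi_y(w)\neq1\}$. Let $A\subseteq Y$ contain distinct elements $y$ and $y'$. Then $(\psi_y,\psi_{y'})$ maps $\Lambda$ onto $F\times F$. So there are $j=|F|^2$ elements $s_1,\ldots,s_j$ of length $O(\lambda)$ whose images are all the elements of $F\times F$.

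Some tuple $t\in F^j$ equals $(\psi_z(s_i))_i$ for at least $|F|^{-j}|A|$ elements $z\in A$. The relations satisfied by $t$ form a subgroup of index at most $|F|$ in the free group of rank $j$, and this subgroup is generated by words of bounded length. Since $|F|<|F\times F|$, one of these words, evaluated at the $s_i$, has non-trivial image under $(\psi_y,\psi_{y'})$. So we obtain $w$ of length $O(\lambda)$ with
$$0<|{\rm supp}(w)\cap A|\leq(1-|F|^{-j})|A| .$$
Starting from $A=Y$ and iterating, we find $n=O(\log(2|Y|))$ elements of length $O(\lambda)$ whose supports meet in exactly one point $y_1$.

If $y_1$ lies in the supports of $w$ and $w'$, then, as $F$ is simple and non-abelian, it lies in the support of $[w,hw'h^{-1}]$ for some $h\in\Lambda$ of length $O(\lambda)$. That support is contained in ${\rm supp}(w)\cap{\rm supp}(w')$. We combine the $n$ elements in this way along a balanced binary tree. Each level multiplies the length by $4$ and adds $O(\lambda)$. The result has support $\{y_1\}$ and length $O(n^2\lambda)$. Products of boundedly many of its conjugates, by elements of length $O(\lambda)$, represent all elements of $\Lambda/y_1$.
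\end{proof}

In the following, $p$ is a prime that does not divide $2e|F|$. Implied constants do not depend on $p$, unless $p$ has been fixed.

\begin{proposition}\label{switch}
Let $v$ be a moving place with $q_v\equiv1\bmod p$ and $q_v/p$ sufficiently large, and put $\n=v^3$. There is a subset $X_v$ of $\G(\oo/\n)$, of proportion at least $(2|W|e^rp)^{-1}$, which consists of elements that are regular with split centralizer modulo $v$, and has the following property.

For each $x\in X_v$ there are at most $e|F|$ elements $w_i\in\Gamma(\n)$, of length $O(\log^3q_v)$, such that for every $\gamma\in\Gamma$ with $\gamma\equiv x\bmod\n$ one of the elements $\gamma'=\gamma w_i$ satisfies:
\begin{itemize}
\item[$(*)$] $\gamma'\in\Gamma_1$, and $T_{\gamma'}$ has a root $\alpha$ over $K_v$ such that $\alpha(\delta)$ is a $p$-th power in $K_v$ for every $\delta\in\Gamma_1$ that commutes with $\gamma'$.
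\end{itemize}
\end{proposition}

\begin{proof}
Let $\ell$ be the residue characteristic of $v$. Put $\cN=\widehat U\cap\pi^{-1}(U(\n))$ and $\Lambda=\Gamma_1\cap\Gamma(\n)$. So $\Lambda$ is dense in $\cN$, and $\Gamma_1/\Lambda=\widehat U/\cN=\G(\oo/\n)$. We have $\Gamma(\n)/\Lambda=\Gamma/\Gamma_1\cong Z$. By the remark following (\ref{level}), the group $\Lambda$ has generators of length $O(\log q_v)$, and its cosets in $\Gamma$ have representatives of that length. Multiplying by one of $e$ such representatives in $\Gamma(\n)$, we may suppose that $\gamma\in\Gamma_1$. It remains to find at most $|F|$ suitable words in $\Lambda$.

Let $T$ be a split maximal torus of $\G$ over $\oo_v$, with root subgroups $u_\alpha$. Let $a\in\widehat G$ map to an element of $\widetilde G_v$ lying over $\beta^\vee(\varpi_v)$, for a coroot $\beta^\vee$. Conjugation by $\beta^\vee(\varpi_v)$ maps the congruence subgroup of level $\n$ of $U_v$ into $U_v$. On that subgroup it is compatible with $s$, since a pro-$\ell$ group has no non-trivial continuous homomorphism to $Z$. Hence $a^{-1}\cN a\subseteq\widehat U$, and we may define an epimorphism
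$$\psi:\cN\rightarrow F,\qquad\psi(z)=\varphi(a^{-1}za).$$
The commutator with $a$ defines a homomorphism from $s(T(\oo_v))$ to $Z$, which is trivial on $e$-th powers. So, if $\cT$ denotes the group of $e$-th powers in $T(\oo/\n)$, the same formula extends $\psi$ to the preimage $\widehat\cT$ of $\cT$ in $\widehat U$.

The restriction of $\psi$ to $C_1$ defines $\xi=a[\varphi]$. We claim that $s(U_v)$ does not fix $\xi$. Otherwise $\xi$ is fixed by both $s(U_v)$ and $as(U_v)a^{-1}$. Since $\G(\oo_v)$ is a maximal subgroup of $\G(K_v)$, these two groups generate a group that maps onto $\G(K_v)$, and so contains $\widetilde G_v$. Then $v$ is fixing, a contradiction.

As $\G(\oo_v)$ is generated by root subgroups, there is a root $\alpha$ such that $u_\alpha(\oo_v)$ does not fix $\xi$. Let $X_v$ consist of the conjugates of those $x\in\cT$ that are regular modulo $v$ and for which $\alpha(x)$ is a $p$-th power. Such an $x$ has centralizer $T(\oo/\n)$ and is conjugate to at most $|W|$ elements of that group. This gives the stated proportion.

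Conjugating by an element of $\Gamma_1$ of length $O(\log q_v)$, we may suppose that $x\in\cT$. If $\delta\in\Gamma_1$ commutes with an element $\gamma'\equiv x$, then $\delta$ reduces into $T(\oo/\n)$, and $\delta^e\in\widehat\cT$. As $p\nmid e$, it is enough to verify $(*)$ for $\delta\in\Gamma_1\cap\widehat\cT$. By Hensel's lemma we may do so modulo $v$. There are two situations.

\medskip
\noindent{\bf Case I: $F$ is abelian.} Embed $F$ in the additive group of an algebraically closed field $k$ of characteristic $|F|$. The group $\G(\oo/\n)$ acts on ${\rm Hom}(\cN,k)$. The element $\psi$ is fixed by $\cT$, but not by the $\ell$-group $u_\alpha(\oo/\n)$. So it has a non-zero component $\psi_\theta$ along a non-trivial character $\theta$ of the latter group. For $t\in\cT$ we have $t\psi_\theta=\psi_{t\theta}$. If $t$ lies in the stabilizer $\cT_\theta$ of $\theta$, then $\alpha(t)\equiv1\bmod v$.

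Let $\chi:\cT\rightarrow k^\times$ be a character of order $p$ whose kernel consists of the $t$ for which $\alpha(t)$ is a $p$-th power. It is trivial on $\cT_\theta$. So a linear combination of the independent vectors $t\psi_\theta$, with $t\in\cT/\cT_\theta$, is a non-zero homomorphism $\psi':\cN\rightarrow k$ such that $\psi'(tzt^{-1})=\chi(t)\psi'(z)$ for $t\in\widehat\cT$.

Since $\cT$ is abelian and $\chi\neq1$, the group $H^2(\cT,k(\chi))$ vanishes. Hence $\psi'$ extends to a map $c:\widehat\cT\rightarrow k$ with $c(gg')=c(g)+\chi(g)c(g')$. Choose a generator $w$ of $\Lambda$, of length $O(\log q_v)$, with $\psi'(w)\neq0$. As $\chi(\gamma)=1$, we have $c(\gamma w)=c(\gamma)+\psi'(w)$. So $c(\gamma')\neq0$ for $\gamma'=\gamma$ or for $\gamma'=\gamma w$. If $\delta\in\widehat\cT$ commutes with $\gamma'$, then
$$(\chi(\delta)-1)c(\gamma')=(\chi(\gamma')-1)c(\delta)=0 .$$
Thus $\chi(\delta)=1$, as required.

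\medskip
\noindent{\bf Case II: $F$ is not abelian.} Let $Y$ be the set of $\widehat U$-conjugates of $\ker\psi$. The group $\G(\oo/\n)$ acts transitively on $Y$, so $\log|Y|\ll\log q_v$. Put $y_0=u_\alpha(1)\cdot\ker\psi$, and let $\cT_0$ be the stabilizer of $y_0$ in $\cT$. For $t\in\cT_0$, the element $u_\alpha(\alpha(t)-1)$ fixes $\ker\psi$, and hence $\xi$. This has two consequences.

First, the set of $b\in\oo_v$ for which $u_\alpha(b)$ fixes $\xi$ is a proper additive subgroup. It is stable under multiplication by the $2e$-th powers of units. For large $q_v$ these powers generate $\oo_v$ additively, so the set is a proper ideal. Thus $\alpha(t)\equiv1\bmod v$ for $t\in\cT_0$.

Second, $\cT_0$ has trivial image in ${\rm Out}(\cN/y_0)$. Indeed, $u_\alpha(-1)\,t\,u_\alpha(1)=u_\alpha(\alpha(t)-1)\,t$. The first factor has $\ell$-power order and $\ell\nmid|{\rm Aut}\,F|$. The second acts on $\cN/\ker\psi$ by inner automorphisms, because $\psi$ extends to $\widehat\cT$.

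By Lemma~\ref{isolate}, and a conjugation that moves $y_1$ to $y_0$, there are $|F|$ elements $w\in\Lambda$ of length $O(\log^3q_v)$ that represent all elements of $\cN/y_0$ and lie in every other member of $Y$. For $y\in\cT y_0$, let $o$ be the length of the $x$-orbit of $y$. Put $\Psi_w(y)=1$ if $(\gamma w)^o$ acts trivially on $\cN/y$, and $\Psi_w(y)=0$ otherwise. Then $\Psi_w$ is a function on the finite abelian group $B=\cT/\langle x\rangle\cT_0$. It is invariant under translation by every $\delta\in\widehat\cT$ that commutes with $\gamma w$.

The element $(\gamma w)^o$ is the product of $\gamma^o$ and the conjugates $\gamma^{-i}w\gamma^i$ with $0\leq i<o$. So $\Psi_w$ does not depend on $w$ outside the identity of $B$. At the identity it takes both values as $w$ varies, because $\gamma^o$ induces an inner automorphism of $\cN/y_0$. Thus there are $w$ and $w'$ with $\Psi_w-\Psi_{w'}=1$ in the group ring $\Z B$.

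If $\Psi_w$ and $\Psi_{w'}$ were invariant under $b\neq1$ and $b'\neq1$ respectively, then we would have $(1-b)(1-b')=0$ in $\Z B$. This is false, since the coefficient of $1$ is positive. So one of them, say $\Psi_w$, has no non-trivial period. Every $\delta\in\widehat\cT$ that commutes with $\gamma w$ then reduces into $\langle x\rangle\cT_0$, and $\alpha(\delta)$ is a $p$-th power.
\end{proof}

To combine the two propositions we need a version of $(*)$ that is invariant under conjugation. Let $\gamma\in\G(K)$ be regular. A \emph{unit} of $T_\gamma$ is an element of $T_\gamma(K)$ that lies in the maximal compact subgroup of $T_\gamma(K_u)$ for every $u\notin S$. Let $\Delta(\gamma)$ be the group of units $\delta$ with the following property: whenever $g\in\G(K)$ and $g^{-1}\gamma g\in\Gamma_1$, there is an integer $k$ prime to $p$ with $g^{-1}\delta^kg\in\Gamma_1$. Note that $\gamma\in\Delta(\gamma)$ if $\gamma\in\Gamma$.

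Let $\cS_v$ be the set of $\gamma\in\G(K)$ such that $D(\gamma)$ is a unit at $v$, the torus $T_\gamma$ splits over $K_v$, and $\alpha(\Delta(\gamma))\subseteq(K_v^\times)^p$ for some root $\alpha$ of $T_\gamma$. This set is invariant under conjugation, and it contains the elements $\gamma'$ given by Proposition~\ref{switch}.

\begin{corollary}\label{lower}
There is $c_0>0$, independent of $p$, with the following property. Let $Q$ be large, $\tau=(\log Q)^7$ and $p\leq2\tau^2$. If $v$ is a moving place with $Q/2<q_v\leq Q$ and $q_v\equiv1\bmod p$, then $\PP(\gamma\in\cS_v)\geq c_0/p$.
\end{corollary}

\begin{proof}
Let $x\in X_v$. By Proposition~\ref{switch}, $\sum_i\PP(\gamma w_i\in\cS_v\mid\gamma\equiv x)\geq1$, and $|w_i|\ll\tau^{3/7}$. By Proposition~\ref{mixing}, every term equals $\PP(\gamma\in\cS_v\mid\gamma\equiv x)+o(1)$. So this probability is at least $(2e|F|)^{-1}$. Now sum over $x\in X_v$ and use (\ref{level}).
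\end{proof}

\section{Applications to the congruence kernel}

In this section we contradict Corollary~\ref{lower}. We first collect what is common to the two parts of Theorem~\ref{main}, and then treat them in two subsections. For a regular element $\gamma$, let $E_\gamma$ be the splitting field of $T_\gamma$. It contains $K_0$, and $[E_\gamma:K]\leq c_1=6|W|$.

\begin{lemma}\label{generic}
Fix a finite Galois extension $K'/K$ containing $K_0$.
\begin{enumerate}[(i)]
\item With high probability $\gamma$ is regular and ${\rm Gal}(E_\gamma K'/K')=W$.
\item There is $c>0$ such that $\PP(E_\gamma K'=E')\ll\exp(-c\tau/\log\tau)$ for every field $E'$.
\item With high probability $\gamma$ has infinite order and the group of units of $T_\gamma$ has rank $\rk_S\G$.
\item There is $c_2$, depending only on $d$, such that the product of the $q_u$, over the places $u\notin S$ dividing $D(\gamma)$, is at most $\exp(c_2\tau)$ for large $\tau$ and every regular $\gamma$ in the support of $\PP$.
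\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\notin\Sigma$ split completely in $K'$, and fix a conjugacy class of $W$. At least a proportion $1/(2|W|)$ of the elements of $\G(\oo/u)$ are regular with a centralizer of the corresponding type. If $\gamma$ reduces to such an element, then the Frobenius element at $u$ acts on $T_\gamma$ through that class. By (\ref{level}), the subgroup ${\rm Gal}(E_\gamma K'/K')$ of $W$ meets every conjugacy class with high probability. It then equals $W$, which proves (i).

The field $E_\gamma K'$ determines whether $T_\gamma$ splits at $u$. So the event in (ii) excludes a proportion at least $1/(2|W|)$ of the classes modulo $u$. Apply (\ref{level}) to the product of all such $u$ with $q_u\leq c'\tau$, for a small $c'>0$. There are $\gg\tau/\log\tau$ of them, and (ii) follows.

For (iii), note that $g_1mg_2$ is conjugate to $mg$, with $g=g_2g_1$. Suppose that $g$ lies in a fixed compact subset of the open cell $N^-MN^+$, that $m\in\Omega_\tau$ and that $\tau$ is large. Then $mg$ contracts a neighbourhood of the base point of $G_S/MN^+$, and $m^{-1}g^{-1}$ does the same in $G_S/MN^-$. So $mg$ has infinite order and fixes two opposite minimal parabolic subgroups. Hence it is conjugate into $M$, and it centralizes a maximal split torus at each $v\in S$.

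The complement of the open cell is closed of measure zero. So we can write $\omega=\sum\omega_i$, by a partition of unity, in such a way that the pairs $(i,j)$ for which ${\rm supp}\,\omega_j\cdot{\rm supp}\,\omega_i$ leaves the open cell have arbitrarily small total mass. By the last assertion of Lemma~\ref{count}, with high probability $\rk_{K_v}T_\gamma=\rk_{K_v}\G$ for all $v\in S$. As $T_\gamma$ is $K$-anisotropic, (iii) follows from the Dirichlet unit theorem for tori.

Finally, $\sum_{v\in S}\tau_v\leq2\tau$. So $\sum_{v\in S}\log|D(\gamma)|_v$ is at most $O(1)$ plus a multiple of $\tau$ that depends only on $d$. Part (iv) follows from the product formula.
\end{proof}

Next we describe which units lie in $\Delta(\gamma)$. Let $\gamma\in\Gamma$ be regular and let $u\notin\Sigma$. Extend $u$ to $E_\gamma$, and let $\Phi_u$ be the set of roots $\alpha$ with $\alpha(\gamma)\equiv1$. We call $u$ \emph{deep} for $\gamma$ if $u^2$ divides $D(\gamma)$ or if $\Phi_u$ has rank at least $2$. The second condition defines a subvariety of codimension $2$, and the hypersurface $D=0$ is reduced. So $u$ is deep for a proportion $O(q_u^{-2})$ of the classes modulo $u^2$.

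If $u\nmid p$, then the Sylow $p$-subgroup of the maximal compact subgroup of $T_\gamma(K_u)$ is finite and generated by $r$ elements. It is trivial unless
\begin{equation}\label{order}
q_u^j\equiv1\bmod p\quad\mbox{for some }1\leq j\leq c_1 .
\end{equation}

\begin{lemma}\label{units}
Let $p$ be large, and suppose that no place above $p$ divides $D(\gamma)$. If a unit $\delta$ of $T_\gamma$ has trivial $p$-component at every deep place, then $\delta\in\Delta(\gamma)$.
\end{lemma}

\begin{proof}
The hypotheses are invariant under conjugation, and $[\Gamma:\Gamma_1]$ is prime to $p$. So it suffices to show that the $p$-component $t$ of $\delta$ in $T_\gamma(K_u)$ lies in $U_u$, for every $u\notin S$. If $u\in\Sigma$, then $t=1$ by (\ref{order}), as $p$ is large. If $u\notin\Sigma$ does not divide $D(\gamma)$, then $U_u$ contains the maximal compact subgroup of $T_\gamma(K_u)$. If $u$ is deep, then $t=1$.

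In the remaining case $\Phi_u=\{\pm\alpha\}$, and $\alpha(\gamma)-1$ has valuation $1/2$. So the inertia group at $u$ does not fix $\alpha$, and hence interchanges $\alpha$ and $-\alpha$. It fixes the root of unity $\alpha(t)$, since $u\nmid p$. Thus $\alpha(t)=\alpha(t)^{-1}$, and $\alpha(t)=1$.

Let $\gamma_s\in\G(\oo_u)$ be the component of $\gamma$ of order prime to the residue characteristic. Its centralizer is a reductive group over $\oo_u$, whose generic fibre contains $T_\gamma$ and has roots $\pm\alpha$. So $t$ is a torsion point of its centre. That centre is of multiplicative type over $\oo_u$, and therefore $t\in\G(\oo_u)$.
\end{proof}

From now on
$$\tau=(\log Q)^7,\qquad p\leq2\tau^2,\qquad K'=K_0(\zeta_p),$$
where $\zeta_p$ is a primitive $p$-th root of unity. Let $\cP$ be the set of places $v$ of $K$ that split completely in $K'$ and satisfy $Q/2<q_v\leq Q$.

We call a regular element $\gamma\in\Gamma$ \emph{good} if ${\rm Gal}(E_\gamma/K_0)=W$ and there is $\delta\in\Delta(\gamma)$ such that $\gamma$ and $\delta$ are linearly independent in $T_\gamma(K)/T_\gamma(K)^p$. For each good $\gamma$ we fix such a $\delta$, and we put $E'=E_\gamma K'$.

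Let $t=\gamma^i\delta^j$ with $(i,j)\not\equiv(0,0)\bmod p$, and let $\alpha$ be a root. If $p$ is large, then $\alpha(t)$ is not a $p$-th power in $E'$. Indeed, the Galois conjugates of $\alpha$ span a subgroup of index prime to $p$ in the character group of $T_\gamma$. So otherwise $t\in T_\gamma(E')^p$. As $p\nmid[E':K]$, taking norms would give $t\in T_\gamma(K)^p$.

Thus the $p$-th power residue symbol of $\alpha(t)$ is a non-trivial Hecke character $\chi_{\alpha,t}$ of $E'$, unramified outside $S$ and $p$. We call a good element $\gamma$ \emph{balanced} if
\begin{equation}\label{balanced}
\Big|\sum_{\mathfrak Q}\chi_{\alpha,t}({\mathfrak Q})\Big|\leq\frac{|\cP|}{p^2}
\end{equation}
for all these $\alpha$ and $t$. Here $\mathfrak Q$ runs through the primes of $E'$ above those $v\in\cP$ that split completely in $E'$.

\begin{proposition}\label{criterion}
There are $\varepsilon_0>0$ and $p_0$ with the following property. Suppose that $p\geq p_0$, that $Q$ is large, that $|\cP|\geq Q^{1/2}$ and that at least half of the places in $\cP$ are moving. Then $\PP(\gamma\mbox{ is balanced})\leq1-\varepsilon_0$.
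\end{proposition}

\begin{proof}
Let $b(\gamma)$ be the proportion of $v\in\cP$ with $\gamma\in\cS_v$. By Corollary~\ref{lower}, its expectation is at least $c_0/(2p)$.

Suppose that $\gamma$ is balanced. If $\gamma\in\cS_v$, then $v$ splits completely in $E'$. Moreover, for every $\mathfrak Q$ above $v$ there is a root $\alpha$ such that both $\alpha(\gamma)$ and $\alpha(\delta)$ are $p$-th powers modulo $\mathfrak Q$. By orthogonality of characters and (\ref{balanced}), we get $b(\gamma)\leq2|\Phi|/p^2$.

For arbitrary $\gamma$, let $a(\gamma)$ be the proportion of $v\in\cP$ such that, modulo $v$, the element $\gamma$ is regular with split centralizer and some $\alpha(\gamma)$ is a $p$-th power. Then $b(\gamma)\leq a(\gamma)$. Each of these congruence conditions has density at most $|\Phi|/p$. Applying (\ref{level}) to pairs of places, we see that the expectation of $a(\gamma)^2$ is at most $(2|\Phi|/p)^2$. By the Cauchy--Schwarz inequality,
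$$\frac{c_0}{2p}\leq\frac{2|\Phi|}{p^2}+\frac{2|\Phi|}{p}\,\PP(\gamma\mbox{ is not balanced})^{1/2},$$
and the result follows.
\end{proof}

\subsection{Groups of large rank}

In this subsection $p$ is a large fixed prime and $Q\rightarrow\infty$. Put
$$c_3=\frac{\eta}{4d+4},\qquad r_0=r\left\lceil\frac{c_2}{c_3}\right\rceil+2 .$$
These numbers depend only on the type of $\G$.

\begin{lemma}\label{good}
If $\rk_S\G\geq r_0$, then $\PP(\gamma\mbox{ is not good})\leq O(p^{-1/c_1})+o(1)$, where the implied constant does not depend on $p$.
\end{lemma}

\begin{proof}
By (\ref{level}), a place above $p$ divides $D(\gamma)$ with probability $O(1/p)$. Also by (\ref{level}), the probability that some place $u$ with $p^{1/c_1}<q_u\leq\exp(c_3\tau)$ is deep is $O(p^{-1/c_1})$. We discard these two events, and those of probability $o(1)$ in Lemma~\ref{generic}.

By Lemma~\ref{generic}(iv), at most $c_2/c_3$ deep places $u$ have $q_u>\exp(c_3\tau)$. By (\ref{order}) and Lemma~\ref{units}, the group $\Delta(\gamma)$ then contains the kernel of a homomorphism from the group of units to a finite abelian $p$-group with at most $r_0-2$ generators. The group of units has rank at least $r_0$, and a $p$-th root in $T_\gamma(K)$ of a unit is a unit. So the image of $\Delta(\gamma)$ in $T_\gamma(K)/T_\gamma(K)^p$ has dimension at least $2$.

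Finally, $\gamma\notin T_\gamma(K)^p$ with high probability. Indeed, at each of the infinitely many split places $u$ with $q_u\equiv1\bmod p$, a proportion bounded away from zero of the elements of $\G(\oo/u)$ are regular and are not $p$-th powers in their centralizer.
\end{proof}

The next lemma takes the place of GRH.

\begin{lemma}\label{sieve}
Consider the elements $\gamma$ in the support of $\PP$ that are good, are not balanced, and satisfy ${\rm Gal}(E_\gamma K'/K')=W$. They give rise to at most $\exp(O(\tau^{6/7}\log\tau))$ different fields $E_\gamma K'$.
\end{lemma}

\begin{proof}
Let $E_1,\ldots,E_R$ be distinct fields of this kind. We may suppose that $R\leq\exp(\tau)$. For each $i$ choose a character $\chi_i=\chi_{\alpha,t}$ of $E_i$ that violates (\ref{balanced}). Let $L_i$ be obtained by adjoining to $E_i$ the $p$-th roots of the values at $t$ of all characters of the torus. This is a Galois extension of $K'$ of bounded degree. By Lemma~\ref{generic}(iv), its discriminant is $\exp(O(\tau))$. Let $\rho_i$ be the representation of ${\rm Gal}(L_i/K')$ induced from $\chi_i$.

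We claim that $\rho_i$ and $\rho_j$ have no common constituent if $i\neq j$. As $p$ is large, the character group of the torus modulo $p$ is a faithful irreducible $W$-module. By Kummer theory so is $V={\rm Gal}(L_i/E_i)$. An irreducible constituent of $\rho_i$ is non-trivial on $V$. So its kernel meets $V$ trivially, hence centralizes $V$, and hence is trivial. Thus the constituent determines $L_i$. It also determines $E_i$, the fixed field of the Sylow $p$-subgroup of ${\rm Gal}(L_i/K')$. This proves the claim.

By Mackey's formula, $L(s,\rho_i\otimes\overline{\rho_j})$ is a product of Hecke $L$-functions of the field $E_iE_j$. By the claim, all the characters involved are non-trivial if $i\neq j$. So this function is then entire, and its conductor is $\exp(O(\tau))$.

For a prime $\mathfrak q$ of $K'$, let $\lambda_i({\mathfrak q})$ be the trace of Frobenius in $\rho_i$ if $\mathfrak q$ is unramified in $L_i$, and $0$ otherwise. Extend $\lambda_i$ multiplicatively to the squarefree ideals, and by zero to all others. The Dirichlet series of $\lambda_i\overline{\lambda_j}$ is $L(s,\rho_i\otimes\overline{\rho_j})$ times an Euler product. That product is holomorphic for ${\rm Re}\,s>1/2$, and it is at most $\exp(O(\tau))$ for ${\rm Re}\,s\geq3/4$, since only $O(\tau)$ primes ramify. Mellin inversion and the convexity bound \cite[Chapter 5]{IK} give, for $x\geq2$,
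\begin{equation}\label{gram}
\sum_{\mathfrak a}\lambda_i({\mathfrak a})\overline{\lambda_j({\mathfrak a})}\exp(-\Nm{\mathfrak a}/x)\ll
\left\{\begin{array}{ll}x^{3/4}\exp(O(\tau))&\mbox{if }i\neq j,\\ x(\log x)^{O(1)}&\mbox{if }i=j.\end{array}\right.
\end{equation}
The second bound only uses $|\lambda_i({\mathfrak q})|\leq|W|$. Put $J=\lceil A\tau/\log Q\rceil$ and $x=Q^J$, with $A$ a large constant. Then the absolute values of the entries in each row of the matrix (\ref{gram}) have sum $\ll x\tau^{O(1)}$.

Let $\cQ$ be the set of primes of $K'$ above $\cP$. So $|\cQ|\asymp Q/\log Q$, and $|\sum_{{\mathfrak q}\in\cQ}\lambda_i({\mathfrak q})|\gg|\cQ|$ for every $i$. Distribute the elements of $\cQ$ independently at random over $J$ classes. As $J^2=o(|\cQ|)$, Chebyshev's inequality shows that for each $i$, with probability $1-o(1)$, the sum of $\lambda_i$ over every class has absolute value at least $c|\cQ|/J$, for some $c>0$. Fix a partition for which this holds for at least $R/2$ indices $i$.

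Let $\mathcal A$ be the set of products of $J$ primes, one from each class. Its elements have norm at most $x$, so $|\mathcal A|\ll x$. We apply Bessel's inequality to the vectors $(\lambda_i({\mathfrak a})\exp(-\Nm{\mathfrak a}/2x))_{\mathfrak a}$, whose Gram matrix is (\ref{gram}), and obtain
$$\frac R2\left(\frac{c|\cQ|}{J}\right)^{2J}\leq\sum_{i=1}^R\Big|\sum_{{\mathfrak a}\in\mathcal A}\lambda_i({\mathfrak a})\Big|^2\ll x^2\tau^{O(1)}=Q^{2J}\tau^{O(1)}.$$
Hence $\log R\ll J\log(J\log Q)\ll\tau^{6/7}\log\tau$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}(i).}
By Theorem~\ref{known}, it suffices to derive a contradiction from $C_1\neq1$ for anisotropic $\G$. Fix $p\geq p_0$ so large that the term $O(p^{-1/c_1})$ in Lemma~\ref{good} is less than $\varepsilon_0/2$.

We claim that for infinitely many $Q=2^k$ at least half of the places in $\cP$ are moving. Otherwise there is $c>0$ such that, for all large $k$, the fixing places with $2^{k-1}<q_v\leq2^k$ satisfy $\sum1/q_v\geq c/k$. For each such $k$ choose among them a subset with $\sum1/q_v=c/k+O(2^{-k})$. The union $P$ of these subsets has Dirichlet density $c$. By Theorem~\ref{known}(iii), $C^{S\cup P}(\G)=1$. This contradicts Lemma~\ref{fixing}.

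By Lemma~\ref{sieve} and Lemma~\ref{generic}(i),(ii), the probability that $\gamma$ is good but not balanced is at most
$$o(1)+\exp\left(O(\tau^{6/7}\log\tau)-c\tau/\log\tau\right)=o(1).$$
So for large $Q$, the element $\gamma$ is balanced with probability greater than $1-\varepsilon_0$. For the values of $Q$ given by the claim, this contradicts Proposition~\ref{criterion}. $\qed$
\bigskip

As a consequence, the density hypothesis in \cite{Rap} can be removed.

\begin{corollary}
If $\G$ satisfies (MP) and $S$ is infinite, then $C^S(\G)=1$.
\end{corollary}

\begin{proof}
By Theorem~\ref{main}(i), we have $C^{S_0}(\G)=1$ for a sufficiently large finite subset $S_0$ of $S$. So every $S$-arithmetic subgroup $\Lambda$ is open in the $S_0$-congruence topology. Thus $\Lambda=\G(K)\cap H$ for an open subgroup $H$ of $\G(\A_{S_0})$. For $v\in S\setminus S_0$, the group $H$ meets $\G(K_v)$ in a subgroup of finite index, and hence contains it. So $\Lambda$ is an $S$-congruence subgroup.
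\end{proof}

\subsection{Groups of rank at least two}

Under GRH we can let $p$ grow so fast that the deep places do no harm.

\medskip
\noindent{\bf Proof of Theorem~\ref{main}(ii).}
Suppose again that $\G$ is anisotropic and that $C_1\neq1$. If $P$ were a set of $r_0$ fixing places, then part (i) would give $C^{S\cup P}(\G)=1$. So, by Lemma~\ref{fixing}, all but finitely many split places are moving.

Let $Q$ be large and let $\gamma$ be a regular element in the support of $\PP$. By Lemma~\ref{generic}(iv), the integer
$$\prod_{u\notin\Sigma,\ u\mid D(\gamma)}q_u\prod_{j=1}^{c_1}(q_u^j-1)$$
has $O(\tau)$ prime divisors. There are $\gg\tau^2/\log\tau$ primes between $\tau^2$ and $2\tau^2$. So we can choose one of them, $p$, which divides this integer with probability $o(1)$. By (\ref{order}), Lemma~\ref{units} and Lemma~\ref{generic}(iii), with high probability $\Delta(\gamma)$ is the whole group of units of $T_\gamma$, and it has rank at least $2$.

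Suppose that $\gamma=t^p$ with $t\in T_\gamma(K)$. Then the numbers $\alpha(t)$ have bounded degree and logarithmic height $O(\tau/p)=o(1)$. By the theorems of Northcott and Kronecker they are roots of unity, and so $\gamma$ has finite order. By Lemma~\ref{generic}, applied with the field $K_0$, we conclude that $\gamma$ is good with high probability.

The fields $K'$, $E'$ and $E'(\alpha(t)^{1/p})$ have degree $\tau^{O(1)}$, and the logarithms of their discriminants are $\tau^{O(1)}$. Under GRH, the prime ideal theorem for Hecke characters \cite[Chapter 5]{IK} therefore gives $|\cP|\gg Q/(p\log Q)$, and shows that the sums in (\ref{balanced}) are $\ll Q^{1/2}\tau^{O(1)}$. (The primes that are ramified or of degree greater than one over $K$ are absorbed in this bound.) So for large $Q$ every good element is balanced. This contradicts Proposition~\ref{criterion}. $\qed$

\begin{remark}\label{obstacle}
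{\rm The inequality $\rk_S\G\geq r_0$ is used only in Lemma~\ref{good}, to absorb the deep places that are too large for (\ref{level}). One expects that with high probability there are none. This is essentially a question on square divisors of the values of the polynomial $D$, and we cannot answer it in general. A positive answer would give Theorem~\ref{main}(i) with $r_0=2$.}
\end{remark}

\section{Group Rings}

Let $G$ be a finite group and let $A$ be a non-commutative simple component of $\Q G$, with centre $K$. The elements of reduced norm one form a simply connected group $\SL_1(A)$ over $K$, of inner type $A_{n-1}$, where $n$ is the degree of $A$. It satisfies (MP), see \cite[3.5]{PRsurvey}. By the \emph{rank} of $A$ we mean $\rk_S\SL_1(A)$, with $S$ the set of archimedean places. The components of rank $0$ are the totally definite quaternion algebras, whose orders contain only finitely many elements of reduced norm one. The components treated in \cite{JJKSS} by the Poincar\'e theorem have rank $1$.

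The congruence kernel of $\U(\Z G)$ is the kernel of the map from its profinite completion to $\varprojlim\U(\Z G/m\Z G)$. It is finite if and only if the congruence kernel of $\SL_1(A)$ is finite for every non-commutative simple component $A$, see \cite[Section 1]{CdR}. Together with Theorem~\ref{main} and Theorem~\ref{known}(i), this gives the following result.

\begin{theorem}
Let $G$ be a finite group such that $\Q G$ has no simple component of rank $1$. Suppose that one of the following conditions holds.
\begin{enumerate}[(i)]
\item Every non-commutative division algebra among the simple components of $\Q G$ has rank $0$ or rank at least $r_0$, where $r_0$ is the constant of Theorem~\ref{main} for its type.
\item GRH holds.
\end{enumerate}
Then the congruence kernel of $\U(\Z G)$ is finite. Consequently there is a constant $c(G)$ such that every subgroup of finite index in $\U(\Z G)$ has index at most $c(G)$ in a congruence subgroup.
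\end{theorem}

So, for these groups, once a set of units is known to generate a subgroup of finite index, its images in the finite rings $\Z G/m\Z G$ determine that index up to the factor $c(G)$.

If $G$ is nilpotent, then the exceptional division algebras among the components of $\Q G$ are the algebras of Hamilton quaternions over the fields $\Q(\zeta_n,\zeta_{2^{k}}+\zeta_{2^{k}}^{-1})$, where $k\geq2$, $n>1$ is odd and $2$ has odd order modulo $n$ \cite[Section 5]{JJKSS}. All of them have type $A_1$, and the rank is half the degree of the centre. Hence all but finitely many of them satisfy the condition in (i). For example, the congruence kernel of $\U(\Z[Q_8\times C_q])$ is finite for all but finitely many primes $q$, and under GRH for all primes $q\geq5$. Under GRH the congruence kernel of $\U(\Z G)$ is also finite for every group $G$ of odd order, since all non-commutative components of $\Q G$ then have odd degree, and so rank at least $2$.

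\end{document}
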